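\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=2.4cm]{geometry}
\usepackage[colorlinks=true,allcolors=blue]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{example}[theorem]{Example}
\numberwithin{equation}{section}

\newcommand{\Z}{\mathbf Z}
\newcommand{\Q}{\mathbf Q}
\newcommand{\R}{\mathbf R}
\newcommand{\C}{\mathbf C}
\newcommand{\PP}{\mathbf P}
\newcommand{\FF}{\mathbb F}
\newcommand{\cF}{\mathcal F}
\newcommand{\cC}{\mathcal C}
\newcommand{\cO}{\mathcal O}
\newcommand{\cP}{\mathcal P}
\newcommand{\cX}{\mathcal X}
\newcommand{\cN}{\mathcal N}
\newcommand{\et}{\mathrm{\acute et}}
\newcommand{\lse}{\mathrm{lse}}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\Sq}{Sq}
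\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Pic}{Pic}
\DeclareMathOperator{\CH}{CH}
\DeclareMathOperator{\SH}{SH}
\DeclareMathOperator{\Th}{Th}
\DeclareMathOperator*{\colim}{colim}

\title{Wu Formulas over the Integers\\ and the Complete Set of Hecke Relations}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Carmeli, Shusterman and Zehavi proved a mod-$2$ Wu formula for regular schemes that are flat and projective over a ring of $S$-integers containing $1/2$. We prove a Wu formula at every prime $p$ for every regular separated flat scheme of finite type over $\Z$. Neither projectivity nor the invertibility of $p$ is assumed. The coefficients are syntomic complexes truncated at the real points, and the operations are the motivic reduced powers, which exist over $\Z$ by work of Bachmann and Hopkins. We deduce that the universal mod-$p$ relations among the Chern classes of $D$-dimensional arithmetic schemes are exactly the Brown--Peterson relations of complex $D$-folds. They have no archimedean error term. They are identities when $p$ is invertible, or when the scheme is proper and semistable at $p$; in general they hold modulo the kernel of the Artin--Verdier pairing. In top degree they hold in the Chow group of zero-cycles of every regular projective flat scheme. For instance, in odd dimension the top Chern class is divisible by $2$. In dimension one this is Hecke's theorem on the different, including the primes above $2$.
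\end{abstract}

\tableofcontents

\section{Introduction}

Consider three divisibility statements:
\begin{enumerate}
\item the different of a number field is a square in the class group (Hecke);
\item a smooth complex projective variety of odd dimension has even Euler characteristic;
\item on a smooth complex projective surface, $c_1^2+c_2$ is divisible by $2$ and by $3$.
\end{enumerate}
The last two follow from Wu's formula. Carmeli, Shusterman and Zehavi \cite{CSZ} discovered an arithmetic Wu formula which implies the first after $2$ is inverted. We extend their formula to all regular arithmetic schemes and all primes, and we determine all the resulting congruences between Chern classes. Statement (1) turns out to be the one-dimensional case of an arithmetic form of (2), and (3) has an arithmetic form as well.

We begin with the topological formula. Fix a prime $p$ and put $\Lambda=\FF_p[c_1,c_2,\dots]$, with $\deg c_k=k$. Let $P=\sum P^i$ be the ring automorphism of the degree completion of $\Lambda$ that acts on Chern roots by $t\mapsto t+t^p$. Here $P^i$ raises degree by $i(p-1)$. Put
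\[
 w=\prod_l(1+t_l^{p-1}),\qquad v=P^{-1}(w)=\sum_i v_i,\qquad \deg v_i=i(p-1).
\]
The $v_i$ are the mod-$p$ Todd polynomials of Hirzebruch \cite{Hi}. On a smooth complex projective variety $Y$, Wu's formula for the reduced powers ($P^i=\Sq^{2i}$ if $p=2$) reads
\begin{equation}\label{eq:top}
 \int_Y P^i(x)=\int_Y v_i(T_Y)\,x .
\end{equation}

Now let $X$ be regular, flat and projective over $B=\Spec\cO_{K,S}$, with $2$ invertible on $B$. In \cite{CSZ}, Steenrod squares are constructed on the modified compactly supported cohomology $\widehat H^*_c(X,\FF_2)$, and the associated Wu class is shown to be
\begin{equation}\label{eq:csz}
 U_X=\Sq^{-1}\bigl(w^{\et}(T_{X/B}+\cO_X^{\oplus3})\bigr).
\end{equation}
It follows that certain polynomials in the Chern classes and in the Kummer class $\beta$ of $-1$ vanish modulo an archimedean ideal. The ideal appears because the instability relations fail on $\widehat H^*_c$.

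In this paper an \emph{arithmetic scheme} is a connected regular scheme $X$ that is separated, flat and of finite type over $\Z$. We write $D$ for its Krull dimension and $T_X\in K_0(X)$ for the class of the dual of its cotangent complex over $\Z$. For $n\ge0$, let $\FF_p(n)$ be the syntomic complex of Bhatt--Lurie on $X_{\et}$. Its restriction to $X[1/p]$ is $\mu_p^{\otimes n}$. To treat the real places we use Scheiderer's site $X_b$, whose coverings are the \'etale coverings that are also surjective on points with values in real closed fields. With $\epsilon\colon X_{\et}\to X_b$ the natural morphism, put
\[
 \cF(n)=\tau^{\le n}R\epsilon_*\FF_p(n).
\]
We denote its cohomology by $H^{a,n}_b(X)$, and its cohomology with compact support by $H^{a,n}_{b,c}(X)$. If $p$ is odd or $X(\R)=\varnothing$, the latter group is $\widehat H^a_c(X,\FF_p(n))$.

\begin{theorem}[Wu formula over $\Z$]\label{thm:wu}
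Let $p$ be any prime and $X$ any arithmetic scheme. The groups $H^{*,*}_{b,c}(X)$ carry a Bockstein $\delta$ of bidegree $(1,0)$ and natural stable operations $P^i$ of bidegree $(2i(p-1),i(p-1))$. The Artin--Verdier trace of $X[1/p]$ extends to an isomorphism $\int_X\colon H^{2D+1,D}_{b,c}(X)\to\FF_p$, and
\[
 \int_X P^i(x)=\int_X v_i(T_X)\,x,\qquad \int_X\delta(y)=0
\]
for all $x\in H^{2m+1,m}_{b,c}(X)$ with $m=D-i(p-1)\ge0$, and all $y\in H^{2D,D}_{b,c}(X)$.

Moreover, \eqref{eq:csz} holds, with $T_X$ in place of $T_{X/B}$, for every arithmetic scheme on which $2$ is invertible.
\end{theorem}

\begin{remark}
In this normalization $\Spec\Z$ has Wu class $1$, and neither $\beta$ nor the three trivial summands occur. Both reappear when the $P^i$ are rewritten in terms of the \'etale squares; see \S\ref{ssec:comparison}.
\end{remark}

For smooth proper varieties over finite fields, Wu formulas are due to Feng \cite{Fe} away from the characteristic and to Carmeli--Feng \cite{CF} at the characteristic. Relative formulas were proved by Benoist \cite{Be} in \'etale cohomology, and by Annala--Elmanto \cite{AE} for motivic and syntomic cohomology in characteristic $p$. Our operations in mixed characteristic rest on the recent preprint of Bachmann and Hopkins \cite{BH}. The results we take from it are stated in Theorem~\ref{thm:BH}.

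To state the second result, define for $y\in\Lambda^r$
\[
 y\cdot P^j=\text{the component of }v\,P^{-1}(y)\text{ of degree }r+j(p-1),
\]
and for $0\le k\le D$ put
\[
 R_D^k=\sum_{j>D-k}\Lambda^{k-j(p-1)}\cdot P^j\ \subset\Lambda^k .
\]
These are the relations of Brown and Peterson \cite{BP}. Among them are the classes $v_i=1\cdot P^i$ of degree at most $D$ with $pi>D$. Polynomials of degree $k>D$ in the Chern classes vanish on $X$ for dimension reasons (\S\ref{ssec:formal}).

We say that $X$ \emph{satisfies known duality at $p$} if either $p$ is invertible on $X$, or $X$ is proper over the ring of integers of a number field with smooth or semistable reduction at the primes above $p$.

\begin{theorem}[Complete Hecke relations]\label{thm:hecke}
Let $D\ge1$, $0\le k\le D$ and $u\in\Lambda^k$. The following are equivalent.
\begin{enumerate}
\item[(i)] $u\in R^k_D$.
\item[(ii)] $u(T_Y)=0$ in $H^{2k}(Y,\FF_p)$ for every smooth complex projective $D$-fold $Y$.
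\item[(iii)] For every arithmetic scheme $X$ of dimension $D$, the class $u(T_X)\in H^{2k}(X,\FF_p(k))$ pairs to zero with $\widehat H_c^{2(D-k)+1}(X,\FF_p(D-k))$.
\item[(iv)] $u(T_X)=0$ in $H^{2k}(X,\FF_p(k))$ for every arithmetic scheme $X$ of dimension $D$ that satisfies known duality at $p$.
\end{enumerate}
\end{theorem}

No condition is imposed at the real places. Both the exact vanishing and the completeness go beyond \cite{CSZ} already for projective schemes over $\cO_K[1/2]$. Related questions for real varieties were studied by Benoist and Wittenberg \cite{BW}. In top degree no hypothesis on the reduction is needed.

\begin{corollary}\label{cor:chow}
Let $X$ be a projective arithmetic scheme of dimension $D$. Let $u\in\Z[c_1,c_2,\dots]$ have degree $D$, and suppose that $p$ divides the Chern number $u$ of every smooth complex projective $D$-fold. Then
\[
 u(T_X)\cap[X]\in p\CH_0(X).
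\]
In particular, $c_D(T_X)\cap[X]\in2\CH_0(X)$ if $D$ is odd.
\end{corollary}

\begin{remark}
We prove no new duality theorem. Outside the two cases in (iv), the relations of degree $k<D$ are therefore obtained only in the form (iii). Also, Theorem~\ref{thm:hecke} classifies relations among the Chern classes alone, and not those that involve $\beta$.
\end{remark}

\subsection{Proof strategies}

\subsubsection{The Wu formula}
The operation $x\mapsto P(x)\,w(T_X)^{-1}$ commutes with Gysin maps. For quasi-projective $X$ this reduces the formula to $\PP^M_\Z$, where the relevant groups are computed from the triviality of the fundamental group and the Brauer group of $\Z$. A general $X$ is the zero section of a vector bundle that is quasi-projective outside a closed subset of large codimension. This is a variant of Totaro's approximation of classifying spaces \cite{To}, and a bound on cohomological dimension lets us ignore the closed subset.

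\subsubsection{The Hecke relations}
The complex $\cF(n)$ is a sheafification of motivic cohomology, so it inherits every unstable identity between motivic operations. The Tate construction does not, and this is why the archimedean ideal disappears. A similar truncation at infinity was used for duality by Flach and Morin \cite{FM}. We prove the motivic instability relations over $\Z$ by showing that their obstruction, which is supported at $p$, is a multiple of the principal divisor $(p)$. For completeness, we reproduce the characteristic numbers of complex $D$-folds on regular divisors that are congruent modulo $p$ to a closed fiber of nontrivial ideal class.

\subsection{Organization of the paper}
Section~\ref{sec:background} collects the results we quote and sets up compact supports. Section~\ref{sec:operations} constructs the operations and proves instability. Section~\ref{sec:wu} proves Theorem~\ref{thm:wu}. Section~\ref{sec:hecke} proves Theorem~\ref{thm:hecke} and Corollary~\ref{cor:chow}.

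\section{Background}\label{sec:background}

Gradings are cohomological, also for spectra. Sheaves of spaces and of spectra are hypercomplete.

\subsection{Motivic cohomology over \texorpdfstring{$\Z$}{Z}}

Let $H\Z$ and $H=H\FF_p$ be Spitzweck's oriented motivic ring spectra \cite{Sp}. They are stable under base change. On smooth schemes over a Dedekind domain or a field they represent Bloch--Levine motivic cohomology, which vanishes in bidegrees $(a,n)$ with $a>2n$. We write $H^{a,n}$ for mod-$p$ motivic cohomology and $\delta$ for its Bockstein. For $\kappa\colon\Spec\FF_p\to\Spec\Z$ one has $\kappa^!H\simeq\Sigma^{-2,-1}H$, and $H^{*,*}(\FF_p)=\FF_p$ is concentrated in bidegree $(0,0)$.

For $p=2$, let $\tau\in H^{0,1}(\Z)$ and $\rho=\delta\tau\in H^{1,1}(\Z)$ be the classes of $-1$. For odd $p$ put $\tau=\rho=0$. For a pointed motivic space $\cX$ one has \cite{Vo,Sp}
\begin{equation}\label{eq:Bmu}
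 \widetilde H^{*,*}(\cX\wedge B\mu_{p+})=\widetilde H^{*,*}(\cX)[[z]]\{1,s\},\qquad z=\delta s,\qquad s^2=\tau z+\rho s,
\end{equation}
where $s$ has bidegree $(1,1)$. The coaction on $s$ and $z$ defines the Milnor classes $\tau_r,\xi_r$ in $H\otimes H$, of weight $p^r-1$. Put $K_n=\Omega^\infty\Sigma^{2n,n}H\Z$.

\begin{theorem}[Bachmann--Hopkins \cite{BH}]\label{thm:BH}\leavevmode
\begin{enumerate}
\item[(a)] Over any base scheme, $H\otimes H$ is the free $H$-module on the Milnor monomials.
\item[(b)] Over $\FF_p$, and for $n\ge1$, the $H$-module $A_n=H\otimes\Sigma^\infty_+K_n$ is cellular. Viewed as a weight-graded complex of $\FF_p$-vector spaces, it is an augmented derived commutative algebra whose augmentation ideal has positive weights. The counit $\Sigma^\infty K_n\to\Sigma^{2n,n}H\Z$ induces a split injection
\[
 QA_n\longrightarrow H\otimes\Sigma^{2n,n}H\Z
\]
from its derived indecomposables.
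\end{enumerate}
\end{theorem}

For (a), see \cite[\S1.2]{BH}. Part (b) is their model for $K_n$ \cite[\S\S1.4--1.5]{BH} combined with the calculation of indecomposables in \cite[\S1.6]{BH}. In their notation, $QA_n$ is free on the monomials of degree $n$ in exterior generators $a_i$ and polynomial generators $b_j$, and the map sets $b_0=1$. They use coefficients $\Z_{(p)}$, which does not change $A_n$.

\subsection{Syntomic complexes and real points}

The complexes $\FF_p(n)$ satisfy the projective bundle formula \cite[\S9.1]{BL}. One has $\FF_p(0)=\FF_p$ and $\FF_p(1)=\operatorname{fib}(p\colon\mathbf G_m\to\mathbf G_m)$. In negative weights, $\FF_p(n)$ is $\mu_p^{\otimes n}$ extended by zero. On an arithmetic scheme and for $n\ge0$, the complex $\FF_p(n)$ lies in degrees $[0,n]$. Its map to the derived direct image of $\mu_p^{\otimes n}$ from $X[1/p]$ is bijective on cohomology sheaves in degrees $<n$ and injective in degree $n$ \cite{BM}.

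For $E\in\SH(\Z)$ and a ring $A$, put
\[
 E^{\lse}(A)=\colim_{A'\to A}E(\Spec A'),
\]
where $A'$ runs through the smooth $\Z$-algebras. The colimit is sifted. Hence this construction respects products, and it commutes with $\Omega^\infty$ if all $E(\Spec A')$ are connective.

\begin{theorem}[{\cite[\S7.1]{BEM}; see also \cite{Bo}}]\label{thm:lisse}
Let $A$ be a henselian local ring and $n\ge0$.
\begin{enumerate}
\item[(a)] There is a natural equivalence $(\Sigma^{0,n}H)^{\lse}(A)\simeq\tau^{\le n}R\Gamma(A,\FF_p(n))$, compatible with products and first Chern classes.
\item[(b)] If $A$ is ind-smooth over $\FF_p$, the natural map from $(\Sigma^{0,n}H\Z)^{\lse}(A)$ to the weight-$n$ motivic cohomology of $A$ is an equivalence.
\end{enumerate}
\end{theorem}

The points of $X_b$ are given by the henselizations of $X$ with separably closed or real closed residue field. The \'etale topos is open in $X_b$, and its closed complement is the real spectrum $X_r$. The cohomology of $X_r$ with constant finite coefficients, with or without compact support, is that of $X(\R)$. For these facts see \cite{Sch}.

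Let $E^\flat_X$ be the sheaf on $X_b$ associated with $E^{\lse}$. Theorem~\ref{thm:lisse}(a) gives
\begin{equation}\label{eq:flat}
 \cF(n)\simeq(\Sigma^{0,n}H)^\flat_X .
\end{equation}
There is a fiber sequence
\begin{equation}\label{eq:cone}
 \cF(n)\longrightarrow R\epsilon_*\FF_p(n)\longrightarrow\cC(n).
\end{equation}
For odd $p$ one has $\cC(n)=0$. For $p=2$, the sheaf $\cC(n)$ is the constant complex on $X_r$ with value $\tau^{>n}R\Gamma(C_2,\FF_2)=\bigoplus_{r>n}\FF_2\beta^r[-r]$. So if the real stalks of a sheaf of spectra $\mathcal G$ lie in degrees $\le r$, then
\begin{equation}\label{eq:orth}
 \Hom(\mathcal G,\cC(n)[a])=0\qquad(a\le n-r).
\end{equation}

\subsection{Compact support and duality}\label{ssec:support}

Compact support on $X_b$ means extension by zero to $\overline X_b$, for a compactification $\overline X$ over $\Z$. By \eqref{eq:cone} and \'etale proper base change, $H^{a,n}_{b,c}(X)$ does not depend on $\overline X$.

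On $X_r$, the complex $R\epsilon_*\FF_p(n)$ is the homotopy fixed points of complex conjugation on $\mu_p^{\otimes n}$. Let $\widehat\cF(n)$ be the fiber of the map from $R\epsilon_*\FF_p(n)$ to the corresponding Tate construction. Tate cohomology of $X(\C)$ localizes to $X(\R)$. Hence the compactly supported cohomology of $\widehat\cF(n)$ is the modified cohomology $\widehat H^*_c(X,\FF_p(n))$ of \cite{GS,CSZ}. This identification is natural for maps of the underlying \'etale sheaves of spectra.

The real stalks of $\widehat\cF(n)$ are homotopy orbits, so they lie in degrees $\le0$. By \eqref{eq:orth}, the map $\widehat\cF(n)\to R\epsilon_*\FF_p(n)$ lifts uniquely to $\cF(n)$. We obtain
\[
 \gamma\colon\widehat H^a_c(X,\FF_p(n))\longrightarrow H^{a,n}_{b,c}(X).
\]
This map is $H^{*,*}_b(X)$-linear, because the obstruction lies in $\Hom(\widehat\cF(n)\otimes\cF(k),\cC(n+k)[-1])=0$.

\begin{theorem}[Duality]\label{thm:duality}
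If $X$ satisfies known duality at $p$, then for $0\le k\le D$ the product
\[
 H^a(X,\FF_p(k))\times\widehat H^{2D+1-a}_c(X,\FF_p(D-k))\longrightarrow\widehat H^{2D+1}_c(X,\FF_p(D))\cong\FF_p
\]
is a perfect pairing.
\end{theorem}

For $p$ invertible this is Artin--Verdier duality \cite[Theorem 4.6]{GS} together with absolute purity. In that case the trace is normalized by the classes supported at closed points. It is therefore preserved by Gysin maps and by extension by zero from a nonempty open subscheme. The semistable case is due to Sato \cite[Theorem 1.2.2]{Sa}. His complexes agree with the $\FF_p(n)$ by \cite{BM}, and their product is the unique one extending the product over $\Z[1/p]$.

\begin{lemma}\label{lem:vanishing}
Let $V$ be an arithmetic scheme and $Z\subset V$ a closed subscheme of dimension $d$, flat over $\Z$. For $a>n+d$ there is a natural surjection
\[
 \widehat H^a_c(Z[1/p],\mu_p^{\otimes n})\longrightarrow H^a_c(Z_b,\cF(n)_V|_Z).
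\]
In particular, the target vanishes if $n>d$ and $a\ge2n$.
\end{lemma}

\begin{proof}
Let $Z^\circ$ be the open subtopos $Z[1/p]_{\et}$ of $Z_b$. Its closed complement is $Z_{\FF_p}\sqcup Z_r$. A noetherian $\FF_p$-scheme of dimension $d-1$ has $p$-cohomological dimension at most $d$ \cite[X, 5.1]{SGA}, and $\dim Z(\R)\le d-1$. Since $\cF(n)$ lies in degrees $\le n$, the complement has no compactly supported cohomology in degrees $>n+d$. So $H^a_c(Z^\circ,\mu_p^{\otimes n})$, defined by extension by zero to $\overline Z_b$, surjects onto the target.

The cone of $R\Gamma_c(Z^\circ,\mu_p^{\otimes n})\to\widehat R\Gamma_c(Z[1/p],\mu_p^{\otimes n})$ is $R\Gamma_c(Z(\R),\mu_p^{\otimes n})_{hC_2}$, which lies in degrees $\le d-1$. Hence this map is an isomorphism in degrees $a>d$. This proves the first assertion.

The fibers of $Z$ over $\Z$ have dimension at most $d-1$, and $\widehat H^r_c(\Z[1/p],-)$ vanishes on constructible sheaves for $r>3$ \cite[II.3]{Mi}. So the source vanishes for $a>2d+1$. This gives the second assertion.
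\end{proof}

\section{Stable Steenrod operations over the integers}\label{sec:operations}

\subsection{Construction and formal properties}\label{ssec:formal}

Using Theorem~\ref{thm:BH}(a), define
\[
 P^i\colon H\longrightarrow\Sigma^{2i(p-1),\,i(p-1)}H\qquad\text{in }\SH(\Z)
\]
as the operation dual to the Milnor monomial $\xi_1^i$. Over $\Q$ it is Voevodsky's reduced power \cite{Vo,HKO}. By the definition of the Milnor classes, $P(s)=s$ and $P(z)=z+z^p$.

\begin{lemma}\label{lem:generic}
Let $S$ be $\Z$ or $\Z[1/p]$, let $E$ be $H\Z$, $H$ or $H\otimes H$, and let $n$ be divisible by $p-1$. A map $E\to\Sigma^{a,n}H$ over $S$ that vanishes over $\Q$ is zero.
\end{lemma}

\begin{proof}
The $H$-module $H\otimes H\Z$ is a summand of $H\otimes H$, and all Milnor monomials have weight divisible by $p-1$. So it suffices to show that $H^{a,n}(S)\to H^{a,n}(\Q)$ is injective whenever $p-1$ divides $n$.

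The kernel of $H^{*,*}(\Z)\to H^{*,*}(\Z[1/p])$ is spanned by the class of the divisor $(p)$, which is zero. The group $H^{a,n}(\Z[1/p])$ vanishes for $a>n+1$ and otherwise injects into $H^a_{\et}(\Z[1/p],\FF_p)$ \cite{Ge}. The latter injects into $H^a(\Q,\FF_p)$. This is clear for $a\le1$. For $a\ge2$ the group maps isomorphically to $H^a(\R,\FF_p)$, by Tate's Euler characteristic formula if $a=2$ and by Poitou--Tate if $a\ge3$.
\end{proof}

By Lemma~\ref{lem:generic}, the Cartan formula over $\Q$ implies
\begin{equation}\label{eq:cartan}
 P(xy)=P(x)P(y)+\tau\,\delta P(x)\,\delta P(y)
\end{equation}
as an identity of maps out of $H\otimes H$ in $\SH(\Z)$. Through \eqref{eq:flat}, the maps $\delta$ and $P^i$ act on the sheaves of spectra $\cF(n)$. They therefore act on cohomology with any supports, and \eqref{eq:cartan} holds there.

The stacks $B\mathrm{GL}_r$ and $[\mathbf A^r/\mathrm{GL}_r]$ are Zariski-local colimits of smooth affine $\Z$-schemes. Their motivic classes thus give Chern classes $c_k(E)\in H^{2k,k}_b(X)$ of a vector bundle $E$, and a Thom class $t_E$ supported on the zero section. The usual identities are inherited from the universal case. In particular, these classes are killed by $\delta$, the operation $P$ acts on Chern classes as it does on $\Lambda$, and $P(t_E)=w(E)t_E$. By \eqref{eq:cartan},
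\begin{equation}\label{eq:linear}
 P(xy)=P(x)P(y),\qquad\delta(xy)=\delta(x)\,y
\end{equation}
whenever $y$ is a Thom class or a polynomial in Chern classes.

A Chern polynomial of degree $k$ already comes from the degree-$2k$ Nisnevich cohomology of a complex in degrees $\le k$, by Theorem~\ref{thm:lisse}(a). It therefore vanishes if $k>\dim X$.

\subsection{Instability}

Over fields the next identity is known; see \cite{Vo} and, at the characteristic, \cite{AE}. We need it over $\Z$.

\begin{proposition}\label{prop:power}
For every pointed motivic space $\cX$ over $\Z$ and every $x\in\widetilde H^{2j,j}(\cX)$, one has $P^jx=x^p$.
\end{proposition}

\begin{proof}
Let $\iota_n\in\widetilde H^{2n,n}(K_n)$ be the reduction of the universal class. Fix $n\ge1$ divisible by $p-1$, and put
\[
 \Delta=P^n\iota_n-\iota_n^p\in\widetilde H^{2pn,pn}(K_n).
\]

\emph{Step 1: $\Delta$ vanishes over $\Z[1/p]$.} We repeat Voevodsky's construction over $S=\Z[1/p,\zeta_p]$, where $\mu_p\cong\Z/p$. The norm structure on $H\Z$ gives a multiplicative total power operation
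\[
 \Pi\colon\widetilde H^{2l,l}(\cX,\Z)\longrightarrow\widetilde H^{2pl,pl}(\cX\wedge B\mu_{p+}),
\]
which over a field is Voevodsky's \cite[Example 7.25 and \S\S13--14]{BHo}. Its restriction to the base point of $B\mu_p$ is the $p$-th power. It multiplies the generator of $\widetilde H^{2,1}(\PP^1)$ by the Euler class $\eta=-z^{p-1}$ of the reduced regular representation.

For $l\ge n$, take the coefficient of $\eta^{l-n}$ in $\Pi(\iota_l)$ with respect to \eqref{eq:Bmu}. These coefficients are compatible with $\PP^1$-suspension. They therefore come from a map $\theta'\colon H\Z\to\Sigma^{2n(p-1),n(p-1)}H$ over $S$. By construction $\theta'(\iota_n)=\iota_n^p$, and $\theta'=P^n$ over $\Q(\zeta_p)$ \cite{Vo,HKO}. Let $\theta$ be the transfer of $\theta'$ to $\Z[1/p]$, divided by $p-1$. Then $\theta(\iota_n)=\iota_n^p$, and $\theta=P^n$ over $\Q$. Lemma~\ref{lem:generic} gives $\theta=P^n$ over $\Z[1/p]$.

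\emph{Step 2: $\Delta$ vanishes over $\Z$.} The presheaf $\Sigma^{2n,n}H\Z$ is connective on smooth $\Z$-schemes. So Theorem~\ref{thm:lisse}(b) identifies $\kappa^*K_n$ with the Eilenberg--Mac Lane space over $\FF_p$. By Step 1 and localization,
\[
 \Delta=\kappa_*\omega\qquad\text{for some }\omega\in\widetilde H^{2pn-2,\,pn-1}(K_{n,\FF_p}).
\]
This group is dual to a part of $A_n$ of weight $pn-1$. The filtration of $A_n$ by derived powers of the augmentation ideal is finite in each weight, and its graded pieces are $\mathrm{LSym}^r(QA_n)$. By Theorem~\ref{thm:BH}, the weights of $QA_n$ are at least $n$ and divisible by $p-1$.

If $p$ is odd, then $pn-1$ is not divisible by $p-1$, so $\omega=0$. If $p=2$, only $r=1$ contributes in weight $2n-1$. By the split injection in Theorem~\ref{thm:BH}(b), $\omega$ is then the value of a stable operation on the universal class. By Theorem~\ref{thm:BH}(a), every stable operation over $\FF_2$ lifts to $\Z$. Thus $\omega=\kappa^*\widetilde\omega$ for some $\widetilde\omega$. Hence $\Delta=\widetilde\omega\cdot\kappa_*1=0$, since the divisor $(2)$ is principal.

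\emph{Step 3: classes mod $p$.} Given $x$, choose $r\ge0$ such that $n=j+1+r$ is divisible by $p-1$. On $\cX\wedge(B\mu_p\times(\PP^\infty)^r)_+$, with hyperplane classes $h_1,\dots,h_r$, consider
\[
 x'=\delta(xs)\,h_1\cdots h_r=(\delta x\cdot s+xz)\,h_1\cdots h_r .
\]
It is the reduction of an integral class of bidegree $(2n,n)$, so $P^nx'=x'^p$ by Step 2. By \eqref{eq:Bmu} and \eqref{eq:cartan}, the coefficient of $z^ph_1^p\cdots h_r^p$ is $P^jx$ on the left and $x^p$ on the right.
\end{proof}

\begin{theorem}[Instability]\label{thm:instability}
Let $X$ be an arithmetic scheme, $x\in H^{2m+1,m}_{b,c}(X)$ and $j>m\ge0$. Then $P^jx=0$, except when $p=2$ and $j=m+1$. In that case
\[
 P^{m+1}x=\delta(\rho\,P^mx).
\]
\end{theorem}

\begin{proof}
First let $x$ be the universal class on the motivic space $\Omega^\infty\Sigma^{2m+1,m}H$. Suppose $j\ge m+2$. Apply Proposition~\ref{prop:power} to the external product of $xs$ with $j-m-1$ copies of the generator of $\widetilde H^{2,1}(\PP^1)$. Its $p$-th power is zero. Taking the coefficient of $s$ gives $P^jx=0$.

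For $j=m+1$, apply the proposition to $xs$. This gives
\[
 P^{m+1}(x)\,s+\tau\,\delta P^m(x)\,z=(xs)^p .
\]
For odd $p$ the right side is zero. For $p=2$ it is $x^2(\tau z+\rho s)$, so that
\[
 P^{m+1}x=\rho x^2,\qquad\tau\,\delta P^mx=\tau x^2 .
\]
Applying $\delta$ to the second identity yields $\rho\,\delta P^mx=\rho x^2$. This proves the claim for the universal class.

These identities are homotopies between maps of pointed presheaves of spaces on smooth $\Z$-schemes. Since $\Sigma^{2m+1,m}H$ is connective there, they induce homotopies between the corresponding maps out of the sheaf $\Omega^\infty(\cF(m)[2m+1])$ on $X_b$. Extension by zero and global sections commute with $\Omega^\infty$. The identities therefore hold in $H^{*,*}_{b,c}(X)$.
\end{proof}

\section{Wu classes and Wu formulas}\label{sec:wu}

For $x\in H^{*,*}_{b,c}(X)$ put
\[
 \Phi_X(x)=P(x)\,w(T_X)^{-1}.
\]
Total classes are read degreewise. The trace of an inhomogeneous class means the trace of its component in bidegree $(2D+1,D)$.

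\subsection{The relative formula}

The following is the usual Riemann--Roch argument (compare \cite{Be,AE,CSZ}), carried out on sheaves so that it applies to compact supports.

\begin{proposition}\label{prop:gysin}
Let $g\colon Y\to W$ be a closed immersion of arithmetic schemes, of codimension $c$. Assume that $g$ is the zero section of a vector bundle, or that $W$ is smooth over $\Z$. There are $\FF_p$-linear maps
\[
 g_*\cF(n)_Y\longrightarrow\cF(n+c)_W[2c]
\]
that restrict to the \'etale Gysin maps over $\Z[1/p]$. On $H^{*,*}_{b,c}$ they satisfy
\[
 \Phi_W\circ g_*=g_*\circ\Phi_Y,\qquad\delta\circ g_*=g_*\circ\delta .
\]
\end{proposition}

\begin{proof}
Let $\cN$ be the normal bundle, so that $g^*T_W=T_Y+\cN$. It suffices to construct maps that commute with $\delta$, satisfy the projection formula for the Chern classes of $T_W$, and obey
\begin{equation}\label{eq:RR}
 P(g_*x)=g_*\bigl(P(x)\,w(\cN)\bigr).
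\end{equation}

If $\pi\colon W\to Y$ is a vector bundle, use the composite
\[
 \cF(n)_Y=g^*\pi^*\cF(n)_Y\longrightarrow g^*\cF(n)_W\xrightarrow{\ \cdot\,t_{\cN}\ }g^!\cF(n+c)_W[2c].
\]
The required identities follow from \eqref{eq:linear}, from $P(t_\cN)=w(\cN)t_\cN$, and from the fact that $T_W$ is pulled back from $Y$.

Now let $W$ be smooth over $\Z$. The immersion $g$ is regular. By \cite{DJK} there is a purity transformation $g^*E\otimes\Th(-\cN)\to g^!E$, natural in $E\in\SH(W)$ and compatible with tensor products. Precomposing with multiplication by the Thom class gives an $H_W$-linear map $g_*H_Y\to\Sigma^{2c,c}H_W$. Naturality in $E$ and \eqref{eq:linear} show that this map satisfies the required identities in $\SH(W)$.

For $E\in\SH(Y)$, let $E^\sharp$ be the sheaf on $Y_b$ associated with $U\mapsto E(U)$. There is a multiplicative map $E^\flat_Y\to(E_Y)^\sharp$, natural in $E\in\SH(\Z)$. The analogous map for $W$ is an equivalence, because $W$ is smooth. Moreover $(g_*E)^\sharp\simeq g_*(E^\sharp)$, as one sees on stalks. We obtain
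\[
 g_*\cF(n)_Y\longrightarrow(g_*\Sigma^{0,n}H_Y)^\sharp\longrightarrow(\Sigma^{2c,n+c}H_W)^\sharp=\cF(n+c)_W[2c],
\]
and the identities are inherited.

In both cases, on the \'etale site of $W[1/p]$ the map is multiplication by $g_*1\in H^{2c}_Y(W[1/p],\mu_p^{\otimes c})\cong\FF_p$. At the generic point of $Y$ one sees that this is the cycle class.
\end{proof}

\subsection{Projective space over \texorpdfstring{$\Z$}{Z}}

\begin{lemma}\label{lem:projective}
The group $H^{3,1}_b(\Spec\Z)$ has order $p$. Let $e$ be a generator and $h$ the hyperplane class of $\PP^M_\Z$. Then $H^{2n+1,n}_b(\PP^M_\Z)$ has basis $eh^{n-1}$ for $1\le n\le M+1$, and is zero for all other $n\ge0$. Also $H_b^{2M+2,M+1}(\PP^M_\Z)=0$.
\end{lemma}

\begin{proof}
We use the following facts \cite[I.4, II.2--3]{Mi}.
\begin{itemize}
\item $H^1(\Z,\FF_p)=0$, $H^2(\Z,\FF_p(1))=0$ and $H^3(\Z,\FF_p(1))\cong\FF_p$. For $p=2$ the last group maps isomorphically to $H^3(\R,\FF_2)$.
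\item For $r\ge2$ and $a\ge3$, one has $H^a(\Z,\FF_p(r))=H^a(\Z[1/p],\mu_p^{\otimes r})\cong H^a(\R,\mu_p^{\otimes r})$.
\end{itemize}
The equality in the second item follows from \cite{BM}, since the maximal unramified extension of $\Q_p$ has cohomological dimension one. By the projective bundle formula,
\[
 H^a(\PP^M_\Z,\FF_p(n))=\bigoplus_{l=0}^MH^{a-2l}(\Z,\FF_p(n-l))\,h^l .
\]
For $a\le2n+1$ the terms with $l>n$ have negative degree and vanish. This proves the lemma for odd $p$.

Let $p=2$, and let $\alpha$ generate $H^1(\PP^M(\R),\FF_2)$. The group $H^a(\PP^M_b,\cC(n))$ has as basis the classes $\alpha^l\beta^{a-l}$ with $l\le M$ and $a-l>n$. The class $h$ restricts on the real locus to the equivariant Euler class $\alpha(\alpha+\beta)$. So the map
\[
 \lambda^a\colon H^a(\PP^M_\Z,\FF_2(n))\longrightarrow H^a(\PP^M_b,\cC(n))
\]
is triangular with respect to $l$. Writing $r=n-l$, its diagonal entries are the maps
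\[
 H^{a-2l}(\Z,\FF_2(r))\longrightarrow H^{a-2l}\bigl(\tau^{>r}R\Gamma(\R,\FF_2)\bigr).
\]
For $a=2n+1$ they are all injective, and for $a=2n-1$ they are all surjective. For $a=2n$ they are bijective, apart from $0\to\FF_2$ at $r=1$ and $\FF_2\to0$ at $r=0$.

By \eqref{eq:cone}, $H^{2n+1,n}_b$ is therefore the cokernel of $\lambda^{2n}$. It is nonzero exactly when $r=1$ occurs, that is, when $1\le n\le M+1$. It is then spanned by $\alpha^{n-1}\beta^{n+1}$, which is the image of $\beta^2h^{n-1}$. Thus $e$ is the boundary of $\beta^2$, and $eh^{n-1}$ is a generator. For $n=M+1$ the value $r=0$ does not occur. Then $\lambda^{2n}$ is injective and $\lambda^{2n-1}$ is surjective, so $H^{2n,n}_b=0$.
\end{proof}

\begin{corollary}\label{cor:projective}
If $x\in H^{2n+1,n}_b(\PP^M_\Z)$ with $n\le M$, then the component of $\Phi(x)$ of weight $M+1$ is zero.
\end{corollary}

\begin{proof}
We may take $x=eh^{n-1}$ and $M+1-n=i(p-1)$ with $i>0$. The case $M=0$ of the lemma shows that $P(e)=e$. Hence
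\[
 \Phi(x)=e\,h^{n-1}(1+h^{p-1})^{n-M-2}.
\]
The coefficient of $eh^M$ is $\binom{-i(p-1)-1}{i}=(-1)^i\binom{ip}{i}=(-1)^ip\binom{ip-1}{i-1}$, which is zero mod $p$.
\end{proof}

\subsection{The absolute formula}

\begin{lemma}\label{lem:totaro}
For every arithmetic scheme $X$ and every $N\ge1$, there are a vector bundle $\pi\colon V\to X$ and a finite union $Z\subset V$ of subbundles of corank $N$ such that $V\setminus Z$ is quasi-projective over $\Z$.
\end{lemma}

\begin{proof}
Cover $X$ by finitely many nonempty affine opens $X_l$. As $X$ is regular and separated, $X_l$ is the nonvanishing locus of a section $f_l$ of a line bundle $L_l$. Let $V$ be the total space of $\bigoplus_lL_l^{\oplus N}$, with tautological sections $y_{l,1},\dots,y_{l,N}$ of $\pi^*L_l$. Put
\[
 Z=\bigcup_l\{y_{l,1}=\dots=y_{l,N}=0\}.
\]
The sections $f_l\,y_{l,a_l}\prod_{l'\ne l}y_{l',a_{l'}}^2$ of $\bigotimes_l\pi^*L_l^2$ have affine nonvanishing loci, and the union of these loci is $V\setminus Z$. So this line bundle is ample on $V\setminus Z$.
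\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:wu}, except for its last assertion]
Apply Lemma~\ref{lem:totaro} with $N>D$. Embed $Y=V\setminus Z$ as a closed subscheme of an open $W\subset\PP^M_\Z$. Proposition~\ref{prop:gysin} and extension by zero give maps
\begin{equation}\label{eq:chain}
 H_{b,c}(X)\longrightarrow H_{b,c}(V)\longleftarrow H_{b,c}(Y)\longrightarrow H_{b,c}(W)\longrightarrow H_b(\PP^M_\Z).
\end{equation}
All of them commute with $\Phi$ and $\delta$. A class on $X$ of nonnegative weight acquires on $V$ a weight $n\ge\dim V-D>\dim Z$. For such $n$, Lemma~\ref{lem:vanishing} shows that the leftward arrow is surjective in bidegree $(2n,n)$ and bijective in bidegree $(2n+1,n)$.

Consider the top groups $H^{2d+1,d}_{b,c}$, where $d$ is the dimension of the scheme in question. By Lemma~\ref{lem:vanishing}, each is a quotient of the top modified group of the open part over $\Z[1/p]$. That group is $\FF_p$, and the maps in \eqref{eq:chain} are compatible with these identifications. The last top group is nonzero by Lemma~\ref{lem:projective}. Going from right to left, and using the bijectivity of the leftward arrow, all of them are nonzero. Thus the Artin--Verdier traces descend to isomorphisms, and \eqref{eq:chain} preserves them.

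Now transport a class from $X$ to $\PP^M_\Z$ along \eqref{eq:chain}. Lemma~\ref{lem:projective} gives $\int_X\delta y=0$. Corollary~\ref{cor:projective} gives $\int_X\Phi_X(x)=0$ for $x\in H^{2m+1,m}_{b,c}(X)$ with $m<D$. Hence $\int_X\Phi_X(x)=\int_Xx$ for every $m\ge0$. Apply this to the components of $x\,v(T_X)$. Since $P(v)=w$, we obtain
\[
 \int_Xx\,v(T_X)=\int_XP(x)\,P(v(T_X))\,w(T_X)^{-1}=\int_XP(x).\qedhere
\]
\end{proof}

\subsection{Comparison with the \'etale Wu class}\label{ssec:comparison}

Let $p=2$ be invertible on $X$, and identify every $\mu_2^{\otimes n}$ with $\FF_2$. In weight $n$ one has $\delta=\Sq^1+n\beta$ \cite[Lemma 2.2]{Be}. Over fields, comparisons of the following kind are known; see \cite{BJ,Be}.

\begin{lemma}\label{lem:compare}
In weight $n\ge0$, and as maps of \'etale sheaves of spectra,
\begin{equation}\label{eq:compare}
 P^i=\sum_r\binom{i-n}{r}\beta^r\Sq^{2i-r},\qquad
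 \delta P^i=\sum_r\binom{i-n}{r}\beta^r\Sq^{2i+1-r}.
\end{equation}
\end{lemma}

\begin{proof}
All these maps are pulled back from $\Spec\Z[1/2]$. There the endomorphisms of the constant sheaf of spectra $\FF_2$ form $H^*(\Z[1/2],\FF_2)\otimes\mathcal A$, where $\mathcal A$ is the Steenrod algebra. An element of degree $2i$ is determined by its value on the universal class of degree $2i$. So Proposition~\ref{prop:power} gives $P^i=\Sq^{2i}$ in weight $i$. This is the first formula for $n=i$.

The generator $t$ of $\widetilde H^2(\PP^1)$ satisfies $\Sq(t)=(1+\beta)t$. Hence both sides of the first formula commute with multiplication by $t$, which raises the weight by one. The rule $\theta(xt)=\theta'(x)t$ defines a map $\theta\mapsto\theta'$ on $H^*(\Z[1/2],\FF_2)\otimes\mathcal A$. It is the identity modulo terms of lower degree in $\mathcal A$, so it is bijective. Agreement in one weight thus implies agreement in all weights.

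For the second formula, apply $\Sq^1+(n+i)\beta$ and put $a=i-n$. The coefficient of $\beta^r\Sq^{2i+1-r}$ is
\[
 (a-r+1)\binom a{r-1}+(r+1)\binom ar\equiv\binom ar\pmod2.\qedhere
\]
\end{proof}

Put $\Theta=\Sq^{-1}(1+\beta)=1+\sum_{r\ge0}\beta^{2^r}$. We use two formulas from \cite{CSZ}. The coefficient of $\beta^a$ in the formal series $\Theta^r$ is $\binom{r-a-1}{a}$. For a virtual bundle $E$ of rank $r$, their Chern-root formula says that
\begin{equation}\label{eq:roots}
 \Sq^{-1}(w^{\et}(E))=\sum_kv_k(E)\,\Theta^{r-2k}.
\end{equation}

\begin{proof}[Proof of the last assertion of Theorem~\ref{thm:wu}]
Use \eqref{eq:compare} to define $P^i$ and $\delta P^i$ on $\widehat H^*_c(X,\FF_2)$ in every weight $n\in\Z$. Take $n=D-i$. We claim that
\begin{equation}\label{eq:tatewu}
 \int_XP^ix=\int_Xv_i(T_X)\,x,\qquad\int_X\delta P^iy=0\qquad(x\in\widehat H^{2n+1}_c,\ y\in\widehat H^{2n}_c).
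\end{equation}
The Gysin map of $X\to\mathbf A^1_X$ is multiplication by a class $t$ with $\Sq(t)=(1+\beta)t$. It raises $n$ by one and is compatible with all terms of \eqref{eq:tatewu}. So we may assume $n\ge i$. The obstruction to $\gamma P^i=P^i\gamma$ lies in $\Hom(\widehat\cF(n),\cC(n+i)[2i-1])$, which now vanishes by \eqref{eq:orth}. Likewise $\gamma$ commutes with $\delta$. Thus \eqref{eq:tatewu} follows from the part of the theorem already proved.

The Wu class $U_X$ is defined by $\int_X\Sq(x)=\int_XU_X\,x$. By the Cartan formula,
\[
 \int_X(1+\beta)^a\Sq(x)=\int_XU_X\,\Theta^a\,x .
\]
Here we take $a=i-n=2i-D$. By duality, \eqref{eq:tatewu} says that $U_X\Theta^{2i-D}$ has component $v_i(T_X)$ in degree $2i$ and component $0$ in degree $2i+1$. These conditions, for all $i\ge0$, determine $U_X$ recursively.

The class $\sum_kv_k(T_X)\Theta^{D+2-2k}$ satisfies them. Indeed, for $l\ge0$ the coefficients of $\beta^{2l}$ and $\beta^{2l+1}$ in $\Theta^{2l+2}$ are $\binom1{2l}$ and $\binom0{2l+1}$. Since $T_X$ has rank $D-1$, formula \eqref{eq:roots} gives
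\begin{equation}\label{eq:U}
 U_X=\sum_kv_k(T_X)\,\Theta^{D+2-2k}=\Sq^{-1}\bigl(w^{\et}(T_X+\cO_X^{\oplus3})\bigr).
\end{equation}
This completes the proof.
\end{proof}

\begin{remark}
If $X$ lies over $B=\Spec\cO_{K,S}$, then $T_X$ and $T_{X/B}$ have the same Chern classes mod $2$, by the case $D=1$ of Theorem~\ref{thm:hecke}. So \eqref{eq:U} contains \eqref{eq:csz}. By the same theorem, only the terms with $2k\le D$ survive in \eqref{eq:U}. The infinitely many nonzero components of $U_X$ found in \cite{CSZ} thus all come from powers of $\beta$ multiplying these terms.
\end{remark}

\section{The complete generalization of Hecke's theorem}\label{sec:hecke}

\subsection{The relations}

\begin{proposition}\label{prop:relations}
Let $X$ be an arithmetic scheme of dimension $D$, let $u\in R^k_D$, and put $m=D-k$. Then $\int_Xu(T_X)\,x=0$ for all $x\in H^{2m+1,m}_{b,c}(X)$.
\end{proposition}

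\begin{proof}
We may assume that $u=y\cdot P^j$ with $j>m$. Evaluate all polynomials on $T_X$. By \eqref{eq:linear} and Theorem~\ref{thm:wu},
\begin{equation}\label{eq:adjoint}
 \int_Xy\,P^j(x)=\int_XP\bigl(P^{-1}(y)\,x\bigr)=\int_Xv\,P^{-1}(y)\,x=\int_X(y\cdot P^j)\,x .
\end{equation}
By Theorem~\ref{thm:instability}, the class $yP^j(x)$ is either zero or equal to $\delta(y\rho P^mx)$. In both cases its trace is zero.
\end{proof}

\subsection{Completeness}

The next lemma is the completeness theorem of Brown and Peterson \cite{BP}, in a form that supplies explicit varieties. We include the proof because we need this form. A Milnor hypersurface is given by $\sum_{l=0}^nx_ly_l=0$ in $\PP^n\times\PP^{n'}$, with $1\le n\le n'$.

\begin{lemma}\label{lem:detect}
Let $u\in\Lambda^k\setminus R^k_D$ and $m=D-k$. There is a complex $D$-fold $Y=Y_0\times\PP^{n_1}\times\dots\times\PP^{n_m}$, with $Y_0$ a product of projective spaces and Milnor hypersurfaces, such that
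\[
 \int_Yu(T_Y)\,h_1\cdots h_m\ne0\quad\text{in }\FF_p .
\]
Here $h_l$ is the hyperplane class of $\PP^{n_l}$.
\end{lemma}

\begin{proof}
Let $\cP$ be the quotient of the Steenrod algebra by the Bockstein. Identify $\Lambda$ with $H^*(MU,\FF_p)$ by the Thom isomorphism, taking the $c_k$ to be the Chern classes of the negative of the universal bundle. Then $y\mapsto y\cdot P^j$ is the right action of $\cP$ given by the antipode. By Milnor \cite{Mil}, this module is free. Its generators are counted by a polynomial ring with one variable in each degree $r\ge1$ not of the form $p^a-1$. In each such dimension $r$, choose a projective space or Milnor hypersurface whose Newton number is prime to $p$. The products $Y_0$ of these varieties have linearly independent Chern numbers mod $p$.

Put $A=\FF_p[h_1,\dots,h_m]$. By \eqref{eq:top}, the identity \eqref{eq:adjoint} holds on each $Y=Y_0\times\prod\PP^{n_l}$. So $Y$ defines a linear form $y\otimes a\mapsto\int_Yy(T_Y)\,a$ on the degree-$D$ part of $\Lambda\otimes_\cP A$. These forms are linearly independent: given a relation, evaluate it on $y\otimes h_1^{n_1}\cdots h_m^{n_m}$ for a maximal tuple $(n_l)$ that occurs. By freeness, their number is the dimension of the degree-$D$ part. It therefore suffices to show that $u\otimes h_1\cdots h_m\neq0$.

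Let $I\subset\cP$ be the annihilator of $h_1\cdots h_m$. By freeness, $\Lambda/\Lambda I$ injects into $\Lambda\otimes_\cP A$. So we must check that $I=\sum_{j>m}\cP P^j$. We compare orthogonal complements in the dual algebra $\FF_p[\xi_1,\xi_2,\dots]$. The coaction on $h_1\cdots h_m$ is $\prod_l\sum_{r\ge0}\xi_rh_l^{p^r}$, with $\xi_0=1$. Hence $I^\perp$ consists of the polynomials of ordinary degree at most $m$. By Milnor's coproduct formula, $f$ is orthogonal to $\sum_{j>m}\cP P^j$ exactly when
\[
 f(\xi_1+t,\ \xi_2+\xi_1^pt,\ \xi_3+\xi_2^pt,\ \dots)
\]
has degree at most $m$ in $t$. That degree equals the ordinary degree of $f$, because a nonzero form does not vanish at $(1,\xi_1^p,\xi_2^p,\dots)$.
\end{proof}

\begin{proposition}\label{prop:realize}
There is a number field $K$, depending only on $p$, with the following property. For every $u\in\Lambda^k\setminus R^k_D$, there is an arithmetic scheme $X$ of dimension $D$, projective over $B=\Spec\cO_K[1/p]$, with $u(T_X)\ne0$ in $H^{2k}(X,\mu_p^{\otimes k})$.
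\end{proposition}

\begin{proof}
Let $K/\Q$ be cyclic of degree $p$ and ramified at exactly $p+2$ primes, all congruent to $1$ mod $2p$. By genus theory its class group has $p$-rank at least $p+1$. At most $p$ primes lie above $p$. So there is a line bundle $L$ on $B$ whose class $\ell\in\Pic(B)/p\subset H^2(B,\mu_p)$ is nonzero.

Take $Y$ from Lemma~\ref{lem:detect}, with its standard smooth projective model over $\Z$. A Milnor hypersurface is a projective bundle over its first factor. Since $D\ge1$, there is thus a smooth surjection $Y\to\PP^n$ for some $n\ge1$. By Chebotarev's theorem, $L$ has sections $a_0,\dots,a_n$ whose divisors are distinct closed points $\mathfrak q_0,\dots,\mathfrak q_n$. Define
\[
 F=\{a_0x_0^p+\dots+a_nx_n^p=0\}\subset\PP^n_B,\qquad X=F\times_{\PP^n_B}Y_B .
\]
The scheme $F$ is flat over $B$. Since $p$ is invertible, it is smooth over $B$ except at the $l$-th coordinate point above $\mathfrak q_l$, for each $l$. At that point its equation is congruent to a uniformizer of $B$ modulo the square of the maximal ideal. So $F$ is regular. Hence $X$ is regular, flat and projective over $B$, and of pure dimension $D$.

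The divisor $X\subset Y_B$ has line bundle $\cO(X)=L\otimes\cO_{\PP^n}(p)$, so its class mod $p$ is $\ell$. The pushforward of $u(T_X)h_1\cdots h_m$ to $Y_B$ is therefore
\[
 \ell\cdot u\bigl(T_Y+T_B-\cO(X)\bigr)\,h_1\cdots h_m=\ell\cdot u(T_Y)\,h_1\cdots h_m .
\]
For this equality, note that $\ell$ is the class of the fiber over $\mathfrak q_0$, on which $T_B$ and $\cO(X)$ have trivial Chern classes mod $p$. Pushing forward to $B$ gives $\ell\int_Yu(T_Y)h_1\cdots h_m\ne0$. So $u(T_X)$ is nonzero on some connected component of $X$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:hecke}]
On a complex $D$-fold, \eqref{eq:adjoint}, classical instability and Poincar\'e duality give (i)$\Rightarrow$(ii). The converse is Lemma~\ref{lem:detect}.

The pairing in (iii) is taken with respect to the trace $\int_X\circ\,\gamma$, which extends the Artin--Verdier trace of $X[1/p]$ and is therefore nonzero. Since $\gamma$ is $H^{*,*}_b(X)$-linear, Proposition~\ref{prop:relations} gives (i)$\Rightarrow$(iii). Theorem~\ref{thm:duality} gives (iii)$\Rightarrow$(iv). Proposition~\ref{prop:realize} gives (iv)$\Rightarrow$(i).
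\end{proof}

\subsection{Specializations and examples}

\subsubsection{Zero-cycles}

For a projective arithmetic scheme $X$, unramified class field theory \cite{Sai,KS} says that $\CH_0(X)$ is finite. Sending a closed point to its Frobenius identifies it with the Galois group of the maximal abelian \'etale cover in which all real points split. The homomorphisms from this group to $\FF_p$ form $H^1(X_b,\FF_p)=H^{1,0}_b(X)$.

\begin{proof}[Proof of Corollary~\ref{cor:chow}]
By Theorem~\ref{thm:hecke}, the reduction of $u$ lies in $R^D_D$. Proposition~\ref{prop:relations} gives $\int_X\chi\,u(T_X)=0$ for all $\chi\in H^{1,0}_b(X)$.

Choose a closed immersion $g\colon X\to W=\PP^M_\Z$. By localization, the motivic cohomology of $W$ with supports in $X$, in bidegree $(2M+2,M+1)$, is $\CH_0(X)/p$. The motivic Gysin map sends $u(T_X)$ to $u(T_X)\cap[X]$. By the construction in Proposition~\ref{prop:gysin},
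\[
 g_*u(T_X)\in H^{2M+2}_X(W_b,\cF(M+1))
\]
is the class of this zero-cycle. By Chebotarev's theorem, we can represent the zero-cycle as $\sum n_x[x]$ with all $x\in X[1/p]$. The Gysin map is $\FF_p$-linear on sheaves and preserves traces. So, up to a sign fixed by the normalization of the trace,
\[
 0=\int_X\chi\,u(T_X)=\sum_xn_x\int_W\chi\cdot[x]=\sum_xn_x\,\chi(\mathrm{Frob}_x).
\]
As this holds for all $\chi$, the zero-cycle lies in $p\CH_0(X)$. For odd $D$, the number $c_D$ of a complex $D$-fold is its Euler characteristic, which is even.
\end{proof}

\subsubsection{Low dimensions}

\begin{example}[Hecke's theorem]
For $X=\Spec\cO_K$, the class $c_1(T_X)$ is the class of the different up to sign. Corollary~\ref{cor:chow} says that it is a square in the full class group. For odd $p$ one has $R^1_1=0$, so there is no analogue at odd primes.
\end{example}

\begin{example}[Surfaces and threefolds]
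On every projective arithmetic surface, $c_1^2+c_2$ is divisible by $6$ in $\CH_0$. On every projective arithmetic threefold, $c_1^3$, $c_1c_2$ and $c_3$ are divisible by $2$ in $\CH_0$. If a threefold satisfies known duality at $2$, then also $c_1^2+c_2=0$ in $H^4(X,\FF_2(2))$. The relation $c_3=c_2\cdot P^1$ does not lie in the ideal generated by $v_2=c_1^2+c_2$ and $v_3=c_1c_2$.
\end{example}

\begin{example}[Relative dimension four]
Let $p=2$ and $D=5$. The relations of degree at most $4$ are spanned by
\[
 c_1c_2,\qquad c_1^2c_2,\qquad c_1c_3,\qquad c_1^4+c_2^2+c_4 .
\]
In \cite{CSZ}, the vanishing of $c_1c_2$ and of $c_1^4+c_1c_3+c_2^2+c_4$ is given for projective schemes over $\Z[\sqrt{-1},1/2]$. By Theorem~\ref{thm:hecke}, all four classes vanish on every five-dimensional arithmetic scheme over $\Z[1/2]$. They also vanish on every such scheme that is proper over a ring of integers and semistable above $2$.
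\end{example}

\end{document}
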